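# Gluing matrix factorizations: Donaldson–Thomas categories of compact Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the categories of matrix factorizations on the Darboux charts of a spin-oriented quasi-projective (−1)-shifted symplectic derived scheme glue to a sheaf of 2-periodic dg categories in the analytic topology. Gluing was previously known only after identifying isotopic functors. We also prove that the required orientation exists for stable pairs and ideal sheaves on every projective Calabi–Yau threefold. The main tools are Kontsevich's formality theorem and the vanishing of $\pi_6KO$.

## 1. Introduction

Moduli spaces of sheaves on a Calabi–Yau threefold are (−1)-shifted symplectic [PTVV]. A (−1)-shifted symplectic derived scheme $(\mathbf X,\omega)$ is covered by *Darboux charts* [BBJ, Theorem 5.18]. These are symplectic open immersions $\mathrm{dCrit}(f)\to\mathbf X$, where $f$ is a function on a smooth variety $U$ vanishing on its reduced critical locus. Each chart has a category of matrix factorizations. Kontsevich–Soibelman, Joyce and Toda conjectured that these categories glue, given suitable orientation data.

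Toda [To1, §1.4] formulated a d-critical D/K conjecture in terms of the glued categories. Since they had not been constructed, he proved his wall-crossing theorem for smooth moduli spaces, where coherent sheaves can replace them.

### Previous results

- The perverse sheaves of vanishing cycles glue, given a square root of the virtual canonical bundle [BBDJS]. Joyce and Upmeier [JU] constructed such square roots for Calabi–Yau threefolds.
- Toda [To2] constructed DT categories for local surfaces, using their description as shifted cotangent bundles. There is also an extensive theory for global critical loci; see [BPT]. No such global presentation is known for a general compact threefold.
- The best general result is due to Hennion, Holstein and Robalo [HHR]. Given three $\mathbb Z/2$-valued orientation data, they glue the categories *after forcing $\mathbb A^1$-isotopic functors to be equivalent*. They leave gluing without this identification open.

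### New results

We work over $\mathbb C$ with $\mathbf X$ connected. We call $\mathbf X$ *quasi-projective* if it has a closed immersion into a smooth quasi-projective variety. Write $X^{cl}$ for its truncation, $X$ for the reduced scheme, and $\mathbb L$ for the cotangent complex restricted to $X$.

A *sheaf of categories* is a sheaf, in the analytic topology, with values in the ∞-category of small $\mathbb Z/2$-graded dg categories up to Morita equivalence. This ∞-category is compactly generated and our spaces are finite dimensional. Hence sheafification preserves stalks, and equivalences are detected on stalks.

For a chart $(U,f)$, let $\hat U$ be the formal completion of $U^{an}$ along the critical locus. Let $\mathcal{MF}(U,f)$ be the sheafification of the presheaf sending $W$ to the dg category of finite free matrix factorizations of $f$ over $\mathcal O_{\hat U}(W)$.

Spin orientations are defined in §2. They depend only on the self-dual complex $\mathbb L$ and include the choice of a parity. They are obstructed by a class in $H^2(X,\mathbb Z/2)$ and then one in $H^3(X,\mathbb Z/2)$.

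**Theorem A.** *Let $(\mathbf X,\omega)$ be a quasi-projective (−1)-shifted symplectic derived scheme with a spin orientation $o$ of parity $\epsilon$. Let $c\in\bigoplus_{i\ge1}H^{4i}(X,\mathbb Q)$, for example $c=0$. These data determine, up to equivalence, a sheaf of categories $\mathcal{DT}(\mathbf X,o,c)$ with the following properties.*

1. *For every Darboux chart with $\dim U\equiv\epsilon \pmod 2$, it is equivalent to $\mathcal{MF}(U,f)$ locally on $\mathrm{Crit}(f)$.*
2. *Its Ext sheaves are coherent analytic $\mathcal O_{X^{cl}}$-modules, compatibly with the equivalences in (1). In particular, if $X$ is projective, the category of global sections has finite-dimensional Hom spaces.*
3. *If $\mathbf X=\mathrm{dCrit}(f)$ with $U$ quasi-projective, then for the orientation given by $U$ and $c=(\mathrm{ch}_{2i}T_U)_{i\geq 1}$ it is globally equivalent to $\mathcal{MF}(U,f)$.*

**Theorem B.** *Let $Y$ be any smooth projective threefold with $K_Y\cong\mathcal O_Y$. Let $\mathbf X$ be a component of the derived moduli space, with fixed determinant, of stable pairs $P_n(Y,\beta)$ or of ideal sheaves $I_n(Y,\beta)$, for any $n$ and $\beta$. Then $\mathbf X$ has spin orientations of both parities. Hence it carries a sheaf of DT categories as in Theorem A.*

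Theorem A concerns schemes in the analytic topology, whereas [HHR] treats Deligne–Mumford stacks in the étale topology. Our orientation data have the same shape as theirs, but we do not compare the two notions. We also do not prove wall-crossing formulas, or a global comparison with the perverse sheaf.

### Method

There is no global Darboux chart. However, over a suitable smooth cover $S\to X$ there is a bundle of formal charts with a connection that is flat up to coherent homotopy (§3). It is encoded by a Maurer–Cartan element $\gamma=\sum\gamma_k$, where $\gamma_k$ is a $k$-form with values in $k$-vector fields. In the usual grading of polyvector fields, $\gamma_k$ has degree $2k-1$. So $\gamma$ is inhomogeneous but *odd*, and Kontsevich's formality morphism turns it into a $\mathbb Z/2$-graded curved $A_\infty$-algebra (§4). Its twisted complexes are locally matrix factorizations. The orientation lets us descend from $S$ to $X$ (§5).

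The use of formal geometry follows Gelfand–Kazhdan, Kontsevich [Ko] and Costello [Co]. Curved deformations of this kind were anticipated in physics by Kapustin and Rozansky [KR]. Descent from a bundle of polarizations is modelled on Nadler–Shende [NS].

## 2. Symmetric models and orientations

Let $V$ be a finitely generated projective module over a commutative $\mathbb C$-algebra, and let $q:V\to V^\vee$ be symmetric. Put
$$P(V,q)=[V\xrightarrow{q}V^\vee]$$
in degrees $-1,0$. The identity of $V$ gives a cycle $\theta_0\in(\Lambda^2P(V,q))^{-1}$.

Let $P$ be a complex with a class $\theta\in H^{-1}(\Lambda^2P)$. A *symmetric model* of $(P,\theta)$ is a homotopy class of quasi-isomorphisms $\lambda:P\to P(V,q)$ taking $\theta$ to $[\theta_0]$. An isomorphism of models is an isometry compatible with $\lambda$. A model can be *stabilized* by adding the contractible complex $P(\mathcal O^l,1)$. We apply these notions to $\mathbb L$, with the class induced by $\omega$.

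For a two-term complex $[A\xrightarrow{\partial}A']$, a representative of $\theta$ is a map $\theta:A^\vee\to A'$ with $\theta\partial^\vee$ symmetric. The other representatives are $\theta+\partial\Pi$ with $\Pi\in\mathrm{Sym}^2A$. An invertible representative gives the symmetric model $(A,\theta^{-1}\partial)$.

**Lemma 2.1.** *Over an analytic local ring, two symmetric models of $(P,\theta)$ of the same rank are isomorphic.*

*Proof.* Split off summands $(\mathcal O^l,1)$ until both forms vanish at the closed point. The homotopy equivalence between the two complexes is then an isomorphism. It carries the standard cycle of the second model to a representative $1+q\Pi$ on the first.

The maps $(1+\Pi q)^{-1/2}$ on $V$ and $(1+q\Pi)^{-1/2}$ on $V^\vee$ form a chain automorphism carrying $1+q\Pi$ to $1$. It is homotopic to the identity through $\phi(\Pi q)\Pi$, where $\phi(z)=((1+z)^{-1/2}-1)/z$. ∎

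A *cover* is a smooth surjection $p:S\to X$ with $S$ affine, together with a symmetric model $(V,q)$ of $p^*\mathbb L$ of constant rank $n$. Its *parity* is $n \bmod 2$. A *stable morphism* of covers is an $X$-map $S_1\to S_2$, with an isomorphism between the pulled-back model and a stabilization of the model on $S_1$ with $l$ even.

On a fibre $S_x$, the bundle $\ker q$ is trivial, with fibre $H^{-1}(\mathbb L|_x)$. The nondegenerate quadratic bundle $V/\ker q$ defines a map $S_x\to BO$. Put $d_X=2\dim X$. Call the cover *large* if all these maps are $(d_X+8)$-connected.

**Lemma 2.2.** *Large covers exist. Let $T$ be an affine $X$-scheme, or the space $X(\mathbb C)$ with its ring of continuous functions. Then any constant-rank symmetric model of $\mathbb L$ over $T$ is, after any sufficiently large stabilization, pulled back along an $X$-map from $T$ to a large cover.*

*Proof.* By Jouanolou's trick there is an affine scheme $J$ which is a torsor under a vector bundle on $X$. On $J$, represent $\mathbb L$ by $P=[A\xrightarrow\partial A']$ with $A$ free, and fix a representative $\theta$.

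Let $S$ parametrize triples consisting of a point of $J$, an idempotent $K\times K$ matrix with image $F$ of rank $k$, and $\Pi\in\mathrm{Sym}^2(A\oplus F)$ such that
$$(\theta\oplus0)+(\partial\oplus1)\Pi$$
is invertible. This scheme is affine and smooth over $X$, and it carries a symmetric model with $V=A\oplus F$.

Consider a point of $J$ where $\partial$ has rank $r$, and split $\partial\oplus1$ as $0\oplus\mathrm{id}_{\mathbb C^r\oplus F}$. The displayed map is then block triangular. One diagonal block is invertible because $\omega$ is nondegenerate. The other is an arbitrary symmetric form. So the fibre is homotopy equivalent to the homotopy fibre product
$$\mathrm{Gr}_k(\mathbb C^K)\times_{BU(r+k)}BO(r+k).$$
Its map to $BO$ is $k$-connected when $K\ge2k$. Thus $S$ is large for large $k$.

Now let $\lambda:P\to P(V,q)$ be a model over $T$, where we have chosen a lift $T\to J$. The cone of $\lambda$ is split exact. Hence there is $\varphi:A'\to A$ such that $(\lambda,\varphi\partial):A\to V\oplus A$ is split injective. The resulting quasi-isomorphism $P\to P(V,q)\oplus[A=A]$ is split injective in both degrees, with contractible cokernel. Therefore
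$$P(V,q)\oplus[A=A]\cong P\oplus[F=F]$$
for some projective $F$. The left side is a stabilization, and further stabilization enlarges $F$. Its standard cycle is an invertible representative of $\theta$. This gives the map $T\to S$. ∎

Apply the lemma to a disjoint union. It shows that any two covers of the same parity have stable morphisms to a common large cover.

The map $p$ is a topological submersion. So the inverse image $p^{-1}$ on sheaves of spaces has a left adjoint $p_\sharp$, which commutes with base change [Vo, Lemmas 3.26–3.27]. Put $\mathcal P=p_\sharp(*)$. Its stalk at $x$ is the homotopy type of $S_x$.

**Definition 2.3.** A *spin orientation* of parity $\epsilon$ is a global section of $\tau_{\le2}\mathcal P$, for a large cover of parity $\epsilon$. Stable morphisms between large covers induce equivalences on $\tau_{\le2}\mathcal P$, and we identify orientations along them.

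The stalks of $\tau_{\le2}\mathcal P$ are connected, with $\pi_1=\pi_2=\mathbb Z/2$. When a sphere in $S_x$ is moved to a nearby fibre, $V/\ker q$ changes by a constant summand, by the proof of Lemma 2.1 applied along the sphere. So both homotopy sheaves are constant, and the two obstructions lie in $H^2(X,\mathbb Z/2)$ and $H^3(X,\mathbb Z/2)$.

A continuous section of $p$ gives a section of $\mathcal P$. Lemma 2.2 therefore gives the following.

**Corollary 2.4.** *If $\mathbb L$ has a symmetric model over the continuous functions on $X(\mathbb C)$, then $\mathbf X$ has spin orientations of both parities.*

## 3. A Darboux theorem in families

### Formal families

Fix a cover $S$ and a closed embedding $S\subset\mathbb A^\nu$ with ideal $I$. Let $\Omega$ be the $I$-adic completion of the de Rham complex of $\mathbb A^\nu$. Put $R=\Omega^0$ and $R_0=R/I$. Filter $\Omega$ by giving $I$ weight 2 and one-forms weight 3. Then $\mathrm{gr}^0\Omega=R_0$, $\mathrm{gr}^1\Omega=0$, and $d$ strictly raises the filtration.

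We also use the analytic version $\Omega(O)$, for $O\subset S(\mathbb C)$ open. When $O$ is Stein, everything in this section applies equally to $\Omega(O)$.

A *formal family* is a complete filtered commutative dg $\Omega$-algebra $(B,Q)$ such that
$$\mathrm{gr}\,B=\mathrm{gr}\,\Omega\otimes_{R_0}\mathrm{Sym}_{R_0}P_B .$$
Here the *linear part* $P_B=\mathrm{gr}^1B$ must be a bounded-above complex of finitely generated projective modules. Lifting generators identifies $B$, as a graded algebra, with a completed symmetric algebra over $\Omega$.

Morphisms are filtered dg $\Omega$-algebra maps. A morphism is a *weak equivalence* if its linear part is a quasi-isomorphism. If its linear part is an isomorphism, so is the morphism. Freely adjoining a pair of generators $z,Qz$ of weight one is a weak equivalence. A morphism extends over such a pair by sending $z$ to any element of $F^1$ of the right degree.

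**Lemma 3.1.** *Let $\pi:B_1\to B$ be a weak equivalence with surjective linear part. Every chain section of its linear part lifts to a section of $\pi$.*

*Proof.* Lift it to a section $\sigma$ of graded algebras. Suppose that $Q\sigma-\sigma Q$ raises the filtration by $r\ge1$. Its leading term on generators is a cycle in $\mathrm{Hom}(P_B,\mathrm{gr}^{r+1}\ker\pi)$. This complex is acyclic, because $\mathrm{gr}\,\pi$ is a surjective quasi-isomorphism. Correcting $\sigma$ by a primitive increases $r$. The corrections converge. ∎

Let $DR(B)$ be the completed de Rham complex of $B$ relative to $\Omega$, with de Rham differential $\delta$ of weight zero. Let $Z^2(B)$ be the complex of $\delta$-closed two-forms, with differential $Q$. After choosing generators, contraction with the Euler field, divided by the polynomial degree, is a filtered contracting homotopy for $\delta$ in positive form degrees. Consequently
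$$H^1(DR^{\ge2}(B))=H^{-1}(Z^2(B))=:\mathcal H(B).$$
Weak equivalences induce isomorphisms on $H^*(B)$ and $\mathcal H(B)$, as one sees on associated gradeds. A class in $\mathcal H(B)$ has a *leading term* in $H^{-1}(\Lambda^2P_B)$.

### Jets

Let $A$ be a dg algebra which is a symmetric algebra, over a smooth algebra $A^0$, on projective modules in negative degrees, each of finite rank. Suppose given a map $H^0(A)\to R_0$. Give the kernel of $\Omega\otimes_{\mathbb C}A\to R_0$ weight one, keep the weights on $\Omega$, and complete. Call the result $\mathrm{Jet}(A)$.

Choosing a lift $A^0\to R$ shows that $\mathrm{Jet}(A)$ is a formal family with linear part $\mathbb L_A\otimes R_0$. It is functorial in $A$, and there is a natural map $DR^{\ge2}(A)\to DR^{\ge2}(\mathrm{Jet}(A))$.

Embed $\mathbf X$ in a smooth quasi-projective variety $M$. Successively killing cohomology with vector bundles (Tate's construction) represents $\mathcal O_{\mathbf X}$ by a sheaf $\mathcal R$ of such algebras, with $\mathcal R^0=\mathcal O_M$. Its jets form a sheaf on $S$ with quasi-coherent graded pieces. Since $S$ is affine, global sections compute hypercohomology. We obtain a formal family $\mathcal J$ with linear part $p^*\mathbb L$, and a class $[\omega]\in\mathcal H(\mathcal J)$.

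### Darboux families

A *Darboux family* is a formal family of the form
$$B=\Omega\,\hat\otimes_R\,\widehat{\mathrm{Sym}}(V^\vee)\otimes\Lambda V,$$
with $V$ projective over $R$, whose differential annihilates $\omega_0=\sum\delta\xi_i\,\delta y_i$. Here $y_i\in V^\vee$ and $\xi_i\in V$ are dual local bases, of degrees $0$ and $-1$. Its linear part has the form $P(V/IV,q)$.

**Proposition 3.2.** *Let $\mathcal J$ be any formal family and $[\omega]\in\mathcal H(\mathcal J)$.*

*(a) Every symmetric model $\lambda$ of the leading term of $[\omega]$ is the linear part of a morphism $\mathcal J\to B$ to a Darboux family, taking $[\omega]$ to $[\omega_0]$.*

*(b) Given two such morphisms $\mathcal J\to B$ and $\mathcal J\to B'$, every isomorphism $g$ of their symmetric models lifts to an isomorphism $B\to B'$. The lift preserves $Q$ and $\omega_0$, and commutes with the maps from $H^*(\mathcal J)$.*

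*Proof.* We use Moser's argument twice. Let $\omega_t=\omega_0+t\,\delta\alpha$ with $\alpha\in F^3$. The derivation $v_t$ defined by $\iota_{v_t}\omega_t=-\alpha$ strictly raises the filtration. Its flow therefore converges. The flow is the identity on $\mathrm{gr}\,B$ and carries $\omega_1$ to $\omega_0$.

(a) Adjoin free pairs to $\mathcal J$ so that $\lambda$ extends to a surjection. Its kernel is contractible, so it has the form $N\oplus\partial N$. Lift $N$ to a summand of the generators, and divide by the closed ideal generated by $N$ and $QN$. The quotient $B$ is a formal family with linear part $P(V,q)$.

Represent the image of $[\omega]$ by a cycle in $Z^2(B)$. Subtract $Q$ of a two-form with constant coefficients to make its leading term exactly $\theta_0$. The cycle is now $\omega_0+\delta\alpha$ with $\alpha\in F^3$. Moser's argument supplies generators in which it equals $\omega_0$.

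(b) Adjoin free pairs to $\mathcal J$ and extend both morphisms, so that $P_{\mathcal J}\to P_B\oplus P_{B'}$ is surjective. The chain map $(1,g):P_B\to P_B\oplus P_{B'}$ lifts to $P_{\mathcal J}$ up to homotopy. The homotopy lifts too, by projectivity, so $(1,g)$ lifts strictly.

By Lemma 3.1 this lift comes from a section $B\to\mathcal J$. The composite $B\to\mathcal J\to B'$ has linear part $g$, so it is an isomorphism. It respects $H^*(\mathcal J)$ and the classes $[\omega_0]$.

Under this isomorphism the two forms have the same leading term and differ by $Q\beta$, with $\beta\in Z^2(B)$. Let $\alpha'$ be the Euler primitive of $\beta$. The Euler homotopy commutes with $\mathrm{gr}\,Q$ up to sign, so $Q\alpha'\in F^3$. Apply Moser's argument with $\alpha=\pm Q\alpha'$. Now $v_t=[Q,w_t]$, where $\iota_{w_t}\omega_t=\pm\alpha'$. So the flow commutes with $Q$ and acts trivially on cohomology. ∎

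Fix the Darboux family $B$ obtained from (a) for our cover.

Let $(U,f)$ be a Darboux chart of dimension $n=\mathrm{rk}\,V$, with local coordinates $u_i$. Locally on $S$, lift $u_i\circ p$ to functions $s_i\in\Omega^0(O)$ and put $y_i=u_i-s_i$. The jets of the Koszul algebra of $df$ form a Darboux family
$$B_f=\Omega(O)[[y]][\xi],\qquad Qy_i=-ds_i,\qquad Q\xi_i=\partial_if(s+y).$$

**Corollary 3.3.** *Near every point of $S(\mathbb C)$ above $\mathrm{Crit}(f)$ there is an isomorphism $B\cong B_f$ preserving $Q$, $\omega_0$ and the classes in $H^0$ of algebraic functions on $X^{cl}$.*

*Proof.* Locally, choose a cofibrant model of $\mathcal O_{\mathbf X}$ with finitely many generators in each degree. It maps quasi-isomorphically both to $\mathcal R$ and to the Koszul algebra. Its jets therefore map to both $B$ and $B_f$, taking $[\omega]$ to $[\omega_0]$. Apply Lemma 2.1 and Proposition 3.2(b). ∎

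Charts of dimension $n$ exist at every point: take a chart of minimal dimension [BBJ] and add squares of new variables.

### The Maurer–Cartan element

Regard $\xi_i$ as $\partial/\partial y_i$. Then $B$ consists of $\Omega$-valued formal polyvector fields, and the Poisson bracket of $\omega_0$ is the Schouten bracket. In a local frame of $V$, the derivation $Q-d$ is $\Omega$-linear and symplectic. By the formal Poincaré lemma it is Hamiltonian:
$$Q=d+[\gamma,-],\qquad \gamma=\sum_{k\ge0}\gamma_k\in F^2B,\qquad \gamma_k\in\Omega^k[[y]]\otimes\Lambda^kV. \tag{1}$$
This determines $\gamma$ up to adding a function in $I$. We normalize signs so that for $B_f$ one may take
$$\gamma_f=f(s+y)-\sum ds_i\,\xi_i .$$
This element satisfies
$$d\gamma+\tfrac12[\gamma,\gamma]=0. \tag{2}$$

Consider an isomorphism of Darboux families preserving $Q$ and $\omega_0$. After a linear change of generators it is the identity on the associated graded. Its logarithm is then Hamiltonian, so the isomorphism is
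$$\exp[h,-],\qquad h=\sum_{k\ge1}h_k\in F^3B,\qquad h_k\in\Omega^{k-1}[[y]]\otimes\Lambda^kV. \tag{3}$$
It acts on Hamiltonians by the gauge flow $\dot\gamma_t=-dh-[\gamma_t,h]$. This flow preserves $F^2$ and equation (2).

**Lemma 3.4.** *Locally on $S(\mathbb C)$, exactly one choice of $\gamma$ in (1) satisfies (2).*

*Proof.* For existence, take the gauge transform of $\gamma_f$ supplied by Corollary 3.3. Two solutions differ by a closed formal function vanishing on $S$. Such a function is locally constant, hence zero. ∎

We always use this $\gamma$. By uniqueness, it transforms as a connection under changes of frame, and by the gauge flow under isomorphisms (3).

## 4. Quantization

We use Kontsevich's $L_\infty$-morphism $(\mathcal U_k)_{k\ge1}$ from polyvector fields to polydifferential Hochschild cochains on $\mathbb C[[y_1,\dots,y_n]]$. It has the following properties [Ko, §§6–7].

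- **(K1)** $\mathcal U_1$ is the Hochschild–Kostant–Rosenberg map.
- **(K2)** $\mathcal U_k$ is a sum of $GL_n$-equivariant contractions indexed by graphs, with weights independent of $n$. If the polyvector degrees of the inputs sum to $e$, the output has $e-2k+2$ arguments and involves $e$ derivatives in total.
- **(K3)** For $k\ge2$, $\mathcal U_k$ vanishes if one input is a linear vector field, or if all inputs are vector fields.
- **(K4)** The output vanishes when one of its arguments is constant. For $k\ge2$, $\mathcal U_k$ vanishes when one input is a constant function.

Property (K4) holds because the weight form of a graph with an isolated vertex is pulled back from a configuration space of smaller dimension.

Extend $\mathcal U$ linearly over $\Omega$. The signs in the $L_\infty$ identities depend only on parities, so from now on we reduce gradings modulo 2. In the Lie superalgebra of $\Omega$-valued polyvector fields, $\gamma$ is odd and $h$ is even.

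Let $\mathcal A=\Omega\,\hat\otimes\,\widehat{\mathrm{Sym}}(V^\vee)$, a sheaf on $S(\mathbb C)$, and let $\mu$ be its product. In a local frame set
$$m=\mu+d+\sum_{k\ge1}\frac1{k!}\,\mathcal U_k(\gamma,\dots,\gamma). \tag{4}$$
By (1) and (K2), the part of the $k$-th term with $r$ arguments has form degree $r+2k-2$. Form degrees are at most $\nu$. **So the sum is finite, and no deformation parameter is needed.**

Equation (2) gives $[m,m]=0$. Thus $m=(m_0,m_1,\dots)$ is a curved $A_\infty$-structure with finitely many operations. It is strictly unital by (K4). A change of frame acts on $\gamma$ linearly and adds a linear vector field with one-form coefficients. By (K1)–(K3), $m$ is independent of the frame.

Let $\mathrm{Tw}(O)$ be the $A_\infty$-category of twisted complexes over $\mathcal A(O)$. An object is a finite-dimensional super vector space $E$ with an odd element $D\in\mathrm{End}(E)\otimes\mathcal A(O)$ satisfying
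$$\sum_{r\ge0}m_r(D,\dots,D)=0. \tag{5}$$
The morphism spaces are $\mathrm{Hom}(E,E')\otimes\mathcal A(O)$. The operations are obtained from $m$ by inserting the elements $D$ in all possible ways. Our signs are such that, for an ordinary algebra with curvature $f$, equation (5) reads $D^2=f$.

This is a presheaf of strictly unital, uncurved $A_\infty$-categories. Replace each by its enveloping dg category, which is functorial and quasi-equivalent to it. Let $\mathcal C_S$ be the sheafification.

**Lemma 4.1.** *An isomorphism of Darboux families preserving $Q$ and $\omega_0$ induces an $A_\infty$-isomorphism of the presheaves $\mathrm{Tw}$.*

*Proof.* Linear changes were treated above, so consider (3). Let $m_t$ be the structure (4) attached to $\gamma_t$. The $L_\infty$ identities give
$$\dot m_t=[H_t,m_t],\qquad H_t=\sum_{k\ge0}\frac1{k!}\,\mathcal U_{k+1}(h,\gamma_t,\dots,\gamma_t).$$
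The cochain $H_t$ is independent of the frame, by (K2) and (K3).

We claim that $H_t$ strictly raises the filtration. A term with $e$ derivatives has form degree $e-1$. It therefore raises weight by at least $3(e-1)-e$, which is positive for $e\ge2$. The only term with $e=1$ is the vector field $h_1$, whose coefficients have weight at least 2. This proves the claim.

So the flow of $H_t$ converges to an isomorphism $\Phi=(\Phi_r)_{r\ge0}$ of curved $A_\infty$-algebras. It is strictly unital by (K4).

The part of $H_t$ with $r$ arguments has form degree at least $r-1$. This inequality is preserved by composition of cochains, so $\Phi_r=0$ for $r>\nu+1$. Hence $D\mapsto\sum_r\Phi_r(D,\dots,D)$, and the corresponding formulas on morphisms, are finite sums. They define the required isomorphism, which commutes with restriction. ∎

**Proposition 4.2.** *For every Darboux chart $(U,f)$ of dimension $n$, the sheaf $\mathcal C_S$ is locally equivalent to $p^{-1}\mathcal{MF}(U,f)$ above $\mathrm{Crit}(f)$. The resulting local actions of $p^{-1}\mathcal O^{an}_{X^{cl}}$ on Ext sheaves agree.*

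*Proof.* By Corollary 3.3 and Lemma 4.1 we may take $\gamma=\gamma_f$. This is a function plus a vector field. By (K2), the only possible term of (4) with $k\ge2$ is $\mathcal U_2$ of two vector fields, and it vanishes by (K3). So $\mathcal A$ has its ordinary product, the differential $d-\sum ds_i\,\partial_{y_i}$, and curvature $f(s+y)$.

In other words, $\mathcal A$ is the de Rham complex of $\mathbb C^\nu\times U$ relative to $U$, completed along $S$, with curvature $f$. Since $S\to X$ is smooth, there are local relative coordinates $t_1,\dots,t_\nu$ in which $S$ is cut out by the ideal of $X$ and $t_{j+1},\dots,t_\nu$. Take $O=W\times\Delta$, where $W\subset X$ is open and $\Delta$ is a polydisc in $t_1,\dots,t_j$. The inclusion $\mathcal O_{\hat U}(W)\subset\mathcal A(O)$ gives a functor
$$\mathrm{MF}(\mathcal O_{\hat U}(W),f)\longrightarrow\mathrm{Tw}(O). \tag{6}$$

The Poincaré homotopy in the variables $t$ is $\mathcal O_{\hat U}(W)$-linear. It therefore commutes, in the graded sense, with the differentials of matrix factorizations. So (6) is a quasi-isomorphism on morphism complexes.

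Given an object $(E,D)$ of $\mathrm{Tw}(O)$, write $D=dt_\nu\,a+D'$ with $a$ and $D'$ free of $dt_\nu$. Solve
$$\partial_{t_\nu}g=-ag,\qquad g|_{t_\nu=0}=1$$
by iterated integrals. For a formal variable the series converges formally. For a polydisc variable it converges on all of $O$ modulo each power of the ideal of $S$, by the usual factorial estimate for linear differential equations.

Gauge transformation by the invertible even element $g$ removes $a$. Equation (5) then says that $D'$ is independent of $t_\nu$. Repeating this for each variable shows that $(E,D)$ is isomorphic to an object in the image of (6). Hence (6) is a quasi-equivalence. The sets $O$ form a neighbourhood basis, so the first assertion follows.

For the second, let $a$ be a local algebraic function on $X^{cl}$, represented by a cocycle in $B^0$. Then $\gamma+\varepsilon a$ satisfies (2) over $\Omega[\varepsilon]/\varepsilon^2$. For the deformed structure, the left side of (5) equals $\varepsilon\,c_a(D)$, where $c_a(D)$ is a closed endomorphism of $(E,D)$.

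Apply the proof of Lemma 4.1 over $\Omega[\varepsilon]/\varepsilon^2$, with $\varepsilon$ of weight 3. It shows that the class of $c_a(D)$ is independent of the cocycle and is preserved by the isomorphisms $\Phi$. For $B_f$, (K1) and (K2) give $c_a(D)=a\cdot\mathrm{id}$. So the local actions agree on algebraic functions.

Every analytic germ is congruent to an algebraic one modulo any power of the maximal ideal, and the Ext stalks are finitely generated. By Krull's intersection theorem, the actions agree on analytic functions too. ∎

**Proposition 4.3.** *Up to equivalence, $\mathcal C_S$ depends only on $(\mathbf X,\omega)$ and the cover. A stable morphism $g:S_1\to S_2$ gives an equivalence $g^{-1}\mathcal C_{S_2}\simeq\mathcal C_{S_1}$.*

*Proof.* Independence of $B$ follows from Proposition 3.2(b) and Lemma 4.1. Two resolutions $\mathcal R_i$ on $M_i$ map to a common one on $M_1\times M_2$, obtained by applying Tate's construction to $\mathcal R_1\boxtimes\mathcal R_2\to\mathcal O_{\mathbf X}$. A Darboux family for the common resolution serves for both.

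Suppose $g$ involves no stabilization. Extend it to the ambient affine spaces and pull back the Darboux family. This gives a functor $g^{-1}\mathcal C_{S_2}\to\mathcal C_{S_1}$. It is compatible with the local equivalences (6), so it is an equivalence. Taking $g=\mathrm{id}$ proves independence of the embedding of $S$.

Stabilization by a plane replaces $\gamma$ by $\gamma+ab$, where $a,b$ are new formal variables. The new term of $\omega_0$ is $Q$-exact, so this is again a Darboux family for $\mathcal J$. No edge of a graph differentiates $a$ or $b$. By (K2) and (K4), the new $m$ is the $\mathbb C[[a,b]]$-linear extension of the old one, with $ab$ added to its curvature.

Tensoring with the rank $(1|1)$ factorization $\kappa=(a,b)$ therefore defines a functor between the categories $\mathrm{Tw}$. It commutes with the isomorphisms of Lemma 4.1, so locally it is Knörrer's functor. That functor is fully faithful because $\mathrm{End}(\kappa)$ is the Koszul complex $\mathrm{Kos}(a,b)$. It is a Morita equivalence because $a$ and $b$ act null-homotopically, which makes every object $E$ a retract of
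$$E\otimes\mathrm{Kos}(a,b)\simeq E|_{a=b=0}\otimes(\kappa\oplus\kappa[1]).\qquad∎$$

## 5. Descent: proof of Theorem A

Take a large cover of parity $\epsilon$ and rank $n$. Define a sheaf of spaces $\mathcal G$ on $X$ as follows. Its sections over $W$ are sheaves of categories on $W$, with a central action of $\mathcal O^{an}_{X^{cl}}$ on their Ext sheaves, which are locally equivalent with this action to $\mathcal{MF}(U,f)$ for charts of dimension $n$. We must construct a global section of $\mathcal G$.

Inverse image along $W\times\Delta\to W$ is fully faithful [Lu2, Lemma A.2.9]. So by Proposition 4.2, $\mathcal C_S$ is a section of $p^{-1}\mathcal G$. By adjunction it is a map
$$\mathcal P\longrightarrow\mathcal G. \tag{7}$$

The double loop space of $\mathcal G$ at a sheaf of categories is the space of automorphisms of its identity functor. The central action is a discrete datum and does not affect this. That space is a union of components of the underlying space of a complex of $\mathbb C$-vector spaces. Therefore **the homotopy sheaves $\pi_j\mathcal G$ are rational for $j\ge3$.**

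The classes $\mathrm{ch}_{2i}(V)\in H^{4i}(S,\mathbb Q)$ define a map
$$\rho:\mathcal P\longrightarrow\mathcal Q:=\tau_{\le2}\mathcal P\times\prod_{4\le4i\le d_X+8}K(\mathbb Q,4i).$$
On a fibre $S_x$ the bundle $\ker q$ is trivial, so these classes are the Pontryagin characters pulled back from $BO$. They detect $\pi_*(BO)\otimes\mathbb Q$. Since the cover is large, the homotopy fibres of $\rho$ on stalks are 2-connected and have torsion homotopy groups through degree $d_X+6$. Their reduced rational homology therefore vanishes in that range.

Put $\mathcal G'=\tau_{\le d_X+2}\mathcal G$. We claim that
$$\rho^*:\mathrm{Map}(\mathcal Q,\mathcal G')\longrightarrow\mathrm{Map}(\mathcal P,\mathcal G')$$
is an equivalence. The corresponding statement for $\tau_{\le2}\mathcal G$ holds because the fibres of $\rho$ are 2-connected. Each further stage of the Postnikov tower is controlled by cohomology in degrees at most $d_X+3$, with coefficients in a sheaf of $\mathbb Q$-vector spaces over $\mathcal Q$. The vanishing of the rational homology of the fibres shows that $\rho$ induces isomorphisms on these groups. This proves the claim.

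Thus (7) extends, uniquely up to equivalence, to a map $\mathcal Q\to\mathcal G'$. The pair $(o,c)$ is a section of $\mathcal Q$, so it gives a section of $\mathcal G'$.

Sheaves on $X$ have homotopy dimension at most $d_X$ [Lu1, Theorem 7.2.3.6]. Hence $\Gamma(\mathcal G)\to\Gamma(\mathcal G')$ is bijective on components. Define $\mathcal{DT}(\mathbf X,o,c)$ to be the resulting section of $\mathcal G$. By Proposition 4.3 and the uniqueness of the extension, it is unchanged under stable morphisms of large covers.

*Property (1).* For charts of dimension $n$ this follows from Proposition 4.2, since the stalks of $\mathcal Q$ are connected. For other dimensions of the same parity, stabilize the chart or the cover and use Knörrer's equivalence.

*Property (2).* The cohomology sheaves of a Hom complex of matrix factorizations are coherent over $\mathcal O_{\hat U}$. They are killed by the partial derivatives of $f$, so they are coherent on $X^{cl}$. The same holds for retracts. For projective $X$, finiteness follows from the local-to-global spectral sequence.

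*Property (3).* Use the cover $J\to X$ with model $(T_U,\mathrm{Hess}f)$. For $B$ take the jets of the algebra of polyvector fields on $U$, with generators induced by formal coordinates on the jets of $\mathcal O_U$. Then $\gamma$ is a function plus a vector field, so (6) is globally defined and $\mathcal C_J\simeq p^{-1}\mathcal{MF}(U,f)$.

A continuous section of $J$, followed by a stable morphism to a large cover, gives a section of $\mathcal P$. Its image under (7) is $\mathcal{MF}(U,f)$. Its image under $\rho$ consists of an orientation, which is the one meant in (3), and the classes $\mathrm{ch}_{2i}T_U$. ∎

## 6. Orientations for Calabi–Yau threefolds

We construct a continuous symmetric model and apply Corollary 2.4. In this section $X$ is a finite CW complex, and $r:K\to KO$ is realification.

### A vanishing theorem in real K-theory

For a complex bundle $E$ on a space $Z$, the bundle $E\boxtimes\bar E$ has a Real structure covering the swap on $Z\times Z$. Like Atiyah's power operations, this construction extends to virtual bundles. It gives a natural multiplicative map
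$$N:\tilde K(Z)\to\widetilde{KR}(Z\wedge Z).$$
Write $N_\Delta:K(Z)\to KO(Z)$ for its restriction to the diagonal. For a bundle $E$, the class $N_\Delta(E)$ is that of its Hermitian endomorphisms. In general,
$$N_\Delta(a+b)=N_\Delta(a)+N_\Delta(b)+r(a\bar b). \tag{8}$$

**Proposition 6.1.** *Let $Y$ be a closed spin 6-manifold and $\pi:Y\times X\to X$ the projection. For every $E\in K(Y\times X)$, the class $\pi_!N_\Delta(E)\in KO^{-6}(X)$ lies in the image of $r$.*

*Proof.* Let $Z$ be a sphere $S^j$ or a Moore space $S^j\cup_m e^{j+1}$. We first show that
$$\widetilde{KR}{}^{-6}(Z\wedge Z)=0. \tag{9}$$
With the swap, $S^j\wedge S^j$ is the one-point compactification of $\mathbb C^j$ with complex conjugation. By the Thom isomorphism [At], its group (9) is $\pi_6KO=0$. For a Moore space, $Z\wedge Z$ has an equivariant filtration with three quotients: $S^j\wedge S^j$, a freely permuted pair of $(2j+1)$-spheres, and $S^{j+1}\wedge S^{j+1}$. The middle quotient contributes $\tilde K^{-6}(S^{2j+1})=0$. This proves (9).

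Write $K^0(Y)$ and $K^1(Y)$ as sums of cyclic groups. Represent each summand by a class $a_\alpha\in\tilde K(Y_+\wedge Z_\alpha)$, with $Z_\alpha$ a sphere or a Moore space. The induced map of $KU$-modules
$$\bigvee_\alpha KU\wedge Z_\alpha\to F(Y_+,KU)$$
is an isomorphism on homotopy groups, hence an equivalence.

Choose Spanier–Whitehead dualities $\eta_\alpha:S^{2l}\to Z_\alpha\wedge Z'_\alpha$. The equivalence gives a decomposition $E=\sum E_\alpha$ with
$$E_\alpha\times\beta^l=\eta_\alpha^*(a_\alpha\times b_\alpha),\qquad b_\alpha\in\tilde K(X_+\wedge Z_\alpha'),$$
where $\beta$ is the Bott class. Apply $N$, restrict to the diagonals of $Y$ and $X$, and integrate over $Y$. This gives
$$\pi_!N_\Delta(E_\alpha)\times N(\beta^l)=(\eta_\alpha\wedge\eta_\alpha)^*\big(\pi_!N(a_\alpha)\times N(b_\alpha)\big).$$

The class $\pi_!N(a_\alpha)$ lies in the group (9), so the right side vanishes. The class $N(\beta^l)$ generates $\widetilde{KR}(S^{2l}\wedge S^{2l})=\mathbb Z$, because its underlying complex class is a generator. The Thom isomorphism now gives $\pi_!N_\Delta(E_\alpha)=0$. Conclude by (8), since $\pi_!$ commutes with $r$. ∎

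### Symmetric Fredholm forms

Consider continuous families of complex-bilinear symmetric Fredholm forms on Hilbert bundles over $X$. A form is *nondegenerate* if the associated operator is invertible. We use two standard facts.

- Up to homotopy and addition of nondegenerate families, such families are classified by $KO^{2}(X)=KO^{-6}(X)$. This is the theorem of [AS1], applied to self-adjoint real operators anticommuting with a complex structure. Realification sends a Fredholm family $H_1\to H_2^\vee$ to the associated *hyperbolic* form on $H_1\oplus H_2$.
- On a spin 6-manifold the two half-spinor bundles are dual. The Dirac operator twisted by a real bundle $W$ on $Y\times X$ is then such a family, and its class is $\pi_!W$ [AS2].

Call a family *reducible* if, after adding a nondegenerate family, it is nondegenerate on some subbundle of finite codimension.

**Lemma 6.2.** *A family whose class lies in the image of $r$ is reducible.*

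*Proof.* Hyperbolic families are reducible. Indeed, a Fredholm family over a compact base restricts to an isomorphism between subbundles of finite codimension. It remains to show that reducibility is homotopy invariant.

First, it is invariant under compact perturbation. By Kuiper's theorem, an infinite-dimensional nondegenerate subbundle is isomorphic to $X\times\ell^2$ with its standard bilinear form. A continuous family of compact forms is uniformly small on the span of the basis vectors of large index.

Now subdivide a homotopy so that consecutive forms $b_0,b_1$ are close. Let $G$ be a parametrix of $b_0$, and put $g=(1+G(b_1-b_0))^{1/2}$. This operator is invertible. Modulo compact operators we have $g^\vee b_0=b_0g$, and hence $g^\vee b_0g=b_1$. So $b_1$ is a compact perturbation of a family isomorphic to $b_0$. ∎

### Proof of Theorem B

The space $\mathbf X$ is open in the fibre of the determinant map from the derived stack of perfect complexes to the derived Picard stack [PT, Theorem 2.7; STV]. Represent the universal object on $Y\times X$ by a bounded complex of bundles $E^\bullet$. It has rank one. The tangent complex is $R\pi_*\mathcal End_0(E^\bullet)[1]$, and the symplectic form of [PTVV] induces the Serre trace pairing on it, up to a nonzero constant.

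The GIT constructions of these moduli spaces provide an ample line bundle which is a product of determinants of cohomology of twists of the universal object. That line bundle extends to $\mathbf X$. Since $\mathcal O_{\mathbf X}$ has bounded coherent cohomology, Serre vanishing shows that sections of high powers extend too. So $\mathbf X$ is quasi-projective in our sense.

**Step 1: a Fredholm form.** Let $G$ be a bounded complex of bundles on $Y\times X$ with a nondegenerate graded-symmetric pairing. The Dolbeault complexes
$$C_x=\Omega^{0,*}(Y,G_x)[1]$$
have total differential $d$ and an antisymmetric pairing $C^j\times C^{1-j}\to\mathbb C$. Choose a Ricci-flat metric on $Y$ and Hermitian metrics on $G$ compatible with its pairing. On the Sobolev $H^{1/2}$-completion of $C^{even}$, define
$$b_G(u,v)=(-1)^i\langle(d+d^*)u,v\rangle\qquad(u\in C^{2i}).$$
This form is Fredholm by ellipticity.

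It is also symmetric. The form $\langle du,v\rangle$ is symmetric on even elements and antisymmetric on odd ones. Taking adjoints, $\langle d^*u,v\rangle$ is antisymmetric on even elements. The $d$-term pairs $C^{2i}$ with $C^{-2i}$, and the $d^*$-term pairs $C^{2i}$ with $C^{2-2i}$. So the sign $(-1)^i$ makes both terms symmetric.

**Step 2: its class.** Modulo compact forms, $b_G$ depends only on its principal symbol. We may therefore ignore the differential of $G$ and the choice of bundle metrics.

For $G=\mathcal End(E^\bullet)$, the summands of positive and negative degree are dual to each other, and together they contribute a hyperbolic family. Each summand $\mathcal End(E^i)$ contributes a form on $\Omega^{0,1}\oplus\Omega^{0,3}$ whose symbol is Clifford multiplication. Up to a scalar and a compact form, this is the Dirac form twisted by the Hermitian endomorphisms of $E^i$. Hence
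$$[b_{\mathcal End(E^\bullet)}]\equiv\sum_i\pi_!N_\Delta(E^i)\equiv0\pmod{\mathrm{im}\,r},$$
by Proposition 6.1.

Since the rank is nonzero, there is an orthogonal splitting $\mathcal End=\mathcal End_0\oplus\mathcal O$. The family $b_{\mathcal O}$ is constant, so its class comes from $KO^{-6}(\mathrm{pt})=0$. By Lemma 6.2, the family $b=b_{\mathcal End_0(E^\bullet)}$ is reducible.

**Step 3: a symmetric model.** For $G=\mathcal End_0(E^\bullet)$, every $C_x$ has cohomology only in degrees 0 and 1. The Laplacians in the other degrees are invertible. Hodge theory therefore gives splittings, continuous in $x$,
$$C^0=dC^{-1}\oplus T^0,\qquad C^1=T^1\oplus d^*C^2,$$
where $T^0=\ker d^*$ and $T^1=\ker d$.

The subcomplex $[T^0\to T^1]$, with the restricted pairing, computes the tangent complex with its pairing over the continuous functions on $X$. By elliptic regularity we may complete $T^0$ in $H^{1/2}$ and $T^1$ in $H^{-1/2}$. Then $T^1=(T^0)^\vee$. The form $b$ is the orthogonal sum of the form $\langle du,v\rangle$ on $T^0$ and a nondegenerate family.

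By reducibility, after adding a nondegenerate family to $T^0$ there is a nondegenerate subbundle $H'$ of finite codimension. Its orthogonal complement $V$ has finite rank, and the whole bundle is $V\oplus H'$. Nondegenerate summands give contractible complexes. So the tangent complex is homotopy equivalent, compatibly with the pairings, to $[V\to V^\vee]$, where the map is the restriction of the form to $V$.

Dualizing gives a continuous symmetric model of $\mathbb L$. Corollary 2.4 and Theorem A finish the proof. ∎

In particular, $\det\mathbb L\cong(\det V)^{-2}$ topologically. So for these moduli spaces, Theorem B strengthens the existence of a square root of the virtual canonical bundle.
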